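# A short proof that the Craighero–Gattazzo surface is simply connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a minimal complex surface of general type with $K^2<2\chi$ has finite topological fundamental group. The proof is a dimension count for square-integrable forms on the universal cover that vanish at a random set of points. The Craighero–Gattazzo surface has $K^2=\chi=1$ and trivial algebraic fundamental group, so it is simply connected.

## 1. Introduction

The Craighero–Gattazzo surface $S$ is the minimal resolution of an explicit quintic in $\mathbb P^3_{\mathbb C}$ with four simple elliptic singularities [CG]. It is a numerical Godeaux surface, that is, a minimal surface of general type with $K^2=1$ and $p_g=q=0$. Dolgachev and Werner [DW] proved that $\pi_1(S)$ has no nontrivial finite quotient. Their argument that $\pi_1(S)$ itself is trivial had a gap, and that statement was established by Rana, Tevelev and Urzúa.

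**Theorem 1** ([RTU]). *The Craighero–Gattazzo surface is simply connected.*

The proof in [RTU] computes a stable limit of $S$ in characteristic 7 and shows, with the help of Macaulay2, that an obstruction group vanishes. Deformation theory in mixed characteristic then gives a complex degeneration of $S$. The resolution of its special fibre is identified as a Dolgachev surface, and the van Kampen argument of Lee and Park finishes the proof. To my knowledge this is the only previous proof; see also the recent account in [FPP, §8].

We deduce Theorem 1 from the following result, which appears to be new. Write $\chi=\chi(\mathcal O_X)$.

**Theorem 2.** *Let $X$ be a minimal complex surface of general type with $K_X^2<2\chi$. Then $\pi_1(X)$ is finite.*

*Proof of Theorem 1.* Since $K_S^2=\chi(\mathcal O_S)=1$, the group $\pi_1(S)$ is finite by Theorem 2. It has no nontrivial finite quotient by [DW], so it is trivial. ∎

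The result of [DW] used here is also an input to [RTU]. We use no result of [RTU], and we need no degeneration, deformation theory, positive characteristic or machine computation. The equation of the quintic plays no further role.

### Related results

For the *algebraic* fundamental group, finiteness when $K^2<2\chi$ is classical; see the introduction of [MP]. For numerical Godeaux surfaces that group is cyclic of order at most 5 [Re]. Passing to the topological group is not formal: a recent preprint of Hu and Wu [HW] constructs surfaces with ample canonical class whose fundamental group is infinite and has no nontrivial finite quotient.

The topological group of a numerical Godeaux surface was known when the torsion group has order 4 or 5 [Re], order 3 [CU] or order 2 [DR]. For trivial torsion it was known for particular families, such as the eight-dimensional family of Schreyer and Stenger [SS], whose members are deformation equivalent to Barlow's surface. Theorem 2 and [Re] treat all cases at once.

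**Corollary 3.** *The fundamental group of every numerical Godeaux surface is cyclic of order at most 5. In particular, every numerical Godeaux surface with $H_1(X,\mathbb Z)=0$ is simply connected.*

### The idea

If two sections vanish at a point of a surface, their product vanishes doubly there. A point imposes one linear condition, while a double point imposes three. This suggests the inequality $h^0(2K)\ge 3h^0(K)$ up to an additive constant. On an infinite cover, dimensions are measured per fundamental domain and the constant disappears. The result is $K^2+\chi\ge3\chi$. The role of points in general position is played by independent random points.

Multiplying sections through general points is a classical device going back to Castelnuovo and Terracini. The use of Atiyah's index theorem together with Poincaré series, as in §3, follows Gromov [Gr] and Kollár [Ko]. The dimension in §2 is that of Murray and von Neumann, in the form familiar from the mass transport principle [AL]. The new step is the count in §4.

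### Standing assumptions

For the rest of the paper, suppose that $X$ is as in Theorem 2 and that $\Gamma=\pi_1(X)$ is infinite. We shall reach a contradiction. Put $K=K_X$, and note that $\chi\geq1$.

Noether's inequality on a connected étale cover of degree $d$ gives $dK^2\ge2d\chi-6$. Hence
$$\text{every finite quotient of }\Gamma\text{ has order at most }6. \tag{1}$$
For $X=S$ this is already contained in the result of [DW].

## 2. Dimensions of random subspaces

We consider separable Hilbert spaces with a unitary action of $\Gamma$ and an orthogonal decomposition $\mathcal H=\bigoplus_{\gamma\in\Gamma}\gamma\mathcal H_0$. Let $e_\gamma$ be the projection onto $\gamma\mathcal H_0$, and put $e=e_1$. We need two examples:

- the $L^2$ sections of a Hermitian bundle pulled back to the universal cover $\widetilde X$, where $e$ is restriction to a fundamental domain;
- the space $\ell^2(\Gamma,\mathbb C^n)$, where $e$ is restriction to the identity element.

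Let $\Gamma$ act on a probability space $\Omega$, preserving the measure. A family of operators indexed by $\omega\in\Omega$ is *measurable* if its matrix coefficients are. An *invariant random subspace* is a family of closed subspaces $W_\omega\subset\mathcal H$ such that $W_{\gamma\omega}=\gamma W_\omega$ and the orthogonal projection $P_W$ is measurable. Put
$$\dim_\Gamma W=\mathbb E\operatorname{tr}(eP_We).$$
This is monotone under inclusion. For a nonrandom $\Gamma$-invariant subspace it is the usual von Neumann dimension. The next lemma is standard, and we include its proof.

**Lemma 4.**

(a) *If $\dim_\Gamma W>0$, then $W$ is infinite-dimensional with positive probability.*

(b) *Let $A\subset\mathcal H$ be a closed $\Gamma$-invariant subspace. Let $T_\omega:A\to\mathcal H'$ be a uniformly bounded measurable family of operators with $T_{\gamma\omega}\gamma=\gamma T_\omega$. Then*
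$$\dim_\Gamma A=\dim_\Gamma\ker T+\dim_\Gamma\overline{\operatorname{im}T}.$$

*Proof.* (a) Let $\Omega_n$ be the invariant event $\dim_{\mathbb C}W\le n$. Then
$$n\ \ge\ \mathbb E[1_{\Omega_n}\operatorname{tr}P_W]=\sum_{\gamma}\mathbb E[1_{\Omega_n}\operatorname{tr}(e_\gamma P_We_\gamma)].$$
The infinitely many terms on the right are equal, so they are zero. If $W$ were almost surely finite-dimensional, letting $n\to\infty$ would give $\dim_\Gamma W=0$.

(b) Let $V$ be the partial isometry in the polar decomposition of $T$, extended by zero on $A^\perp$. On $A$ it is the strong limit of $T(T^*T+1/n)^{-1/2}$, so it is measurable and equivariant. We have
$$V^*V=P_A-P_{\ker T},\qquad VV^*=P_{\overline{\operatorname{im}T}}.$$
Using Hilbert–Schmidt norms and invariance of the measure, we get
$$\mathbb E\operatorname{tr}(eV^*Ve)=\sum_\gamma\mathbb E\|e'_\gamma Ve\|_{\rm HS}^2=\sum_\gamma\mathbb E\|e'Ve_{\gamma^{-1}}\|_{\rm HS}^2=\mathbb E\operatorname{tr}(e'VV^*e').$$
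This is the assertion. ∎

The formula for $V$ also shows that the kernel projection of any uniformly bounded measurable family is measurable, whether or not the family is equivariant.

## 3. Square-integrable forms

Fix a Kähler metric on $X$ and pull it back to $\widetilde X$, where it is complete. Let $A_m$ be the Hilbert space of $L^2$ holomorphic sections of $mK_{\widetilde X}$. Changing the metrics on $X$ does not change these spaces.

Let $C\subset\widetilde X$ be compact. The translates of a relatively compact neighbourhood of $C$ have bounded overlap, so the mean value inequality gives
$$\sum_{\gamma\in\Gamma}\sup_C|\gamma u|^2\le \mathrm{const}\cdot\|u\|^2\qquad(u\in A_m). \tag{2}$$
If $C$ lies in a coordinate chart, Cauchy's estimates give the same bound for first derivatives. Taking $C$ to contain a fundamental domain shows that every $u\in A_1$ is bounded. Therefore
$$A_1\cdot A_1\subset A_2. \tag{3}$$

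**Lemma 5.** *We have $\dim_\Gamma A_1\ge\chi$ and $\dim_\Gamma A_2=K^2+\chi$.*

*Proof.* For a Hermitian holomorphic line bundle $L$ on $X$, let $h^j(L)$ be the $\Gamma$-dimension of the space of $L^2$ harmonic $L$-valued $(2,j)$-forms on $\widetilde X$. Atiyah's $L^2$ index theorem [At] states that these numbers are finite and that
$$h^0(L)-h^1(L)+h^2(L)=\chi(X,K+L).$$

Take $L=\mathcal O_X$. By completeness, an $L^2$ harmonic form of top degree is a constant multiple of the volume form. It is zero because $\widetilde X$ has infinite volume. Thus $h^2(L)=0$ and $\dim_\Gamma A_1\ge\chi(X,K)=\chi$.

Now take $L=K$. A high multiple of $K$ defines a birational morphism onto its image. Hence $K$ has a smooth metric whose curvature is semipositive everywhere and positive on a dense open set. Let $\lambda\geq 0$ be the least eigenvalue of the curvature. On a complete Kähler manifold, the Bochner–Kodaira–Nakano inequality [De, Ch. VIII, §4] gives $\int\lambda|\alpha|^2\le0$ for every $L^2$ harmonic $L$-valued $(2,j)$-form $\alpha$ with $j\ge1$. So these forms vanish, and $\dim_\Gamma A_2=\chi(X,2K)=K^2+\chi$. ∎

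The *1-jet* of a section at a point $z$ is its class modulo $\mathfrak m_z^2$. In coordinates it consists of the value and the two first derivatives. A space of sections *generates 1-jets at $z$* if it maps onto this three-dimensional space.

We need one standard fact about fibrations [Xi, §1]. Let a smooth projective surface map onto a smooth curve with connected fibres. Then the image of the fundamental group of a smooth fibre is a normal subgroup, and the quotient is the orbifold fundamental group of the base, with cone points at the multiple fibres. This quotient is either finite or a lattice in the isometry group of the Euclidean or hyperbolic plane. In particular it is residually finite.

**Lemma 6.** *Every nonzero $\Gamma$-invariant subspace of $A_1$ generates 1-jets at some point of $\widetilde X$.*

*Proof.* Take $u\ne0$ in the subspace. On $Y=\{u\ne0\}$ define holomorphic functions $f_\gamma=\gamma u/u$. By (2), the series $\sum|f_\gamma|^2$ converges locally uniformly on $Y$. Suppose the lemma fails. Since $f_1=1$, this forces
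$$df_\gamma\wedge df_\delta=0\qquad\text{for all }\gamma,\delta\in\Gamma. \tag{4}$$

*We first construct a nonconstant rational function on $X$.* For $m\ge2$, the Poincaré series $\Theta_m=\sum_\gamma(\gamma u)^m$ converges by (2) and descends to a section of $mK$ on $X$. On $Y$ put
$$s_m=\Theta_m/u^m=\sum_\gamma f_\gamma^m .$$

For any square-summable family of complex numbers $(a_\gamma)$, the power sums $\sum a_\gamma^m$ with $m\ge2$ determine the set of nonzero $a_\gamma$. Indeed, they are the Taylor coefficients of the meromorphic function $\sum a_\gamma^2/(1-ta_\gamma)$ of $t\in\mathbb C$, whose poles are exactly the reciprocals of the nonzero $a_\gamma$. In particular, some $\Theta_n$ is not identically zero. Fix such an $n$ and consider the rational functions on $X$
$$g_m=\Theta_m^n/\Theta_n^m=s_m^n/s_n^m .$$

Suppose they are all constant. Choose a ball in $Y$ on which $s_n$ has a nowhere vanishing holomorphic $n$th root $\rho$. The power sums $s_m/\rho^m$ of the family $(f_\gamma/\rho)$ are constant on this ball. So each $f_\gamma/\rho$ takes only countably many values, and is therefore constant. As $f_1=1$, every $f_\gamma$ is constant on the ball, hence on $Y$. Now $\|\gamma u\|=\|u\|$ gives $|f_\gamma|=1$. This contradicts square-summability, since $\Gamma$ is infinite.

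Thus some $g=g_m$ is nonconstant. Differentiating the series termwise and using (4), we get
$$dg\wedge df_\gamma=0\qquad\text{for all }\gamma\in\Gamma. \tag{5}$$

*We now show that this contradicts (1).* Blow up $X$ so that $g$ becomes a morphism. This does not change $\Gamma$, and we pull back $u$ together with its line bundle. Let $F$ be a general fibre of the Stein factorization of $g$, and let $N\subset\Gamma$ be the image of $\pi_1(F)$. Since $F$ is general, it is a component of a regular level set of $g$, and some component $\widetilde F$ of its preimage in the universal cover contains a point $y$ with $u(y)\ne0$.

By (5), each $f_\gamma$ is constant on the connected curve $\widetilde F\setminus\{u=0\}$. So $\gamma u=c_\gamma u$ along $\widetilde F$, where $c_\gamma=f_\gamma(y)$. The group $N$ preserves $\widetilde F$, so $\gamma\mapsto c_\gamma$ is a homomorphism $N\to\mathbb C^*$. Hence $|c_\gamma|^2+|c_{\gamma^{-1}}|^2\ge2$ for $\gamma\in N$. Since $\sum|c_\gamma|^2<\infty$, the group $N$ is finite. Then $\Gamma/N$ is infinite and residually finite, contrary to (1). ∎

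## 4. Proof of Theorem 2

Fix $0<p<1$ and a ball $B$ that is relatively compact in a coordinate chart of $\widetilde X$. Let $I=\Gamma\times\{1,\dots,\chi\}$. For the Craighero–Gattazzo surface this is just $\Gamma$.

Choose independent random variables $\omega_i\in B\sqcup\{*\}$, for $i\in I$, as follows. With probability $1-p$ we have $\omega_i=*$. With probability $p$ the point $\omega_i$ is uniformly distributed in $B$, and we then call $i$ *active*. An active index $i=(\gamma,k)$ determines the point
$$x_i=\gamma\omega_i\in\widetilde X.$$
The group $\Gamma$ acts on $I$ by left multiplication. It acts on the product probability space by $(\gamma\omega)_{\gamma i}=\omega_i$, preserving the measure.

We compute values and 1-jets at $x_i$ in the translate by $\gamma$ of the fixed chart. Recording them at the active indices, and recording zero at the others, gives operators
$$T_0:A_1\to\ell^2(I)\quad\text{(values)},\qquad T_1:A_2\to\ell^2(I,\mathbb C^3)\quad\text{(1-jets)}.$$
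They are measurable and equivariant. They are uniformly bounded by (2) and its version for derivatives. If $I_\omega$ denotes the set of active indices, then by definition
$$\dim_\Gamma\ell^2(I_\omega)=p\chi,\qquad\dim_\Gamma\ell^2(I_\omega,\mathbb C^3)=3p\chi. \tag{6}$$

For a finite set $J\subset I$, put
$$W^J=\{u\in A_1: u(x_i)=0\text{ for all active }i\notin J\},$$
and put $W=W^\varnothing=\ker T_0$. The space $W^J$ depends only on the variables $\omega_i$ with $i\notin J$. It increases with $J$, and it contains $W$ with codimension at most $|J|$. Its projection is measurable. The events below are rank conditions involving these projections, so they are measurable too.

**Step 1. Almost surely $W$ is infinite-dimensional.**

Lemma 4(b), Lemma 5 and (6) give $\dim_\Gamma W\ge\chi-p\chi>0$. By Lemma 4(a), $W$ is infinite-dimensional with positive probability. For each finite $J$, this event coincides with the event that $W^J$ is infinite-dimensional. It is therefore a tail event, and it has probability one by Kolmogorov's zero–one law.

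**Step 2. There is a point $z\in\widetilde X$ such that almost surely some $W^J$ generates 1-jets at $z$.**

Let $U$ be the closure of $\bigcup_JW^J$. Its projection is the strong limit of the projections onto $W^J$ along any increasing sequence of finite sets exhausting $I$. So the countably many matrix coefficients of $P_U$ in an orthonormal basis are tail measurable. By the zero–one law, $U$ is almost surely equal to a fixed subspace $U_0$.

The subspace $U_0$ is $\Gamma$-invariant because $U_{\gamma\omega}=\gamma U_\omega$, and it is nonzero by Step 1. By Lemma 6 it generates 1-jets at some point $z$. The 1-jet map at $z$ is continuous and has finite-dimensional target, so it remains surjective on any dense subspace of $U_0$. Thus, almost surely, three elements of $\bigcup_JW^J$ have independent 1-jets at $z$. They lie in a single $W^J$.

**Step 3. Almost surely $W$ generates 1-jets at $z$.**

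Fix a finite set $J$ and an index $i\in J$. Fix also the values of the variables outside $J$, and suppose that $W^J$ is infinite-dimensional and generates 1-jets at $z$. Choose a nonzero $w\in W^J$ whose 1-jet at $z$ is zero. The zero set of $w$ has measure zero. So for almost every value of $\omega_i$, one of the following holds:

- $i$ is inactive, and $W^J=W^{J\setminus\{i\}}$;
- $i$ is active and $w(x_i)\ne0$, so that $W^J=W^{J\setminus\{i\}}\oplus\mathbb Cw$.

In both cases $W^{J\setminus\{i\}}$ generates 1-jets at $z$.

There are only countably many pairs $(J,i)$. By Fubini's theorem and Step 1, the following therefore holds almost surely for all of them: if $W^J$ generates 1-jets at $z$, then so does $W^{J\setminus\{i\}}$. Now start with the set $J$ from Step 2 and remove its elements one at a time.

**Step 4. Almost surely, for every active $i$, the space $W^{\{i\}}$ generates 1-jets at $x_i$.**

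Fix $i$. Since $W^{\{i\}}\supset W$, almost surely $W^{\{i\}}$ contains three sections with independent 1-jets at $z$. As $\widetilde X$ is connected, their 1-jets are independent outside a proper analytic subset, which has measure zero. The space $W^{\{i\}}$ does not depend on $\omega_i$. So by Fubini's theorem, the probability that $i$ is active and $W^{\{i\}}$ fails to generate 1-jets at $x_i$ is zero. The claim follows because $I$ is countable.

**Step 5. The count.**

Take an outcome for which Step 4 holds, and an active index $i$. Choose $v\in W^{\{i\}}$ with $v(x_i)\ne0$, and consider the products
$$vw,\qquad w\in W^{\{i\}}.$$
They lie in $A_2$ by (3). For every active $j\ne i$, both factors vanish at $x_j$, so $vw$ has zero 1-jet there. At $x_i$, multiplication by $v$ is invertible on 1-jets, so these products realize every 1-jet.

The image of $T_1$ therefore contains every vector supported at a single active index. Its closure is thus $\ell^2(I_\omega,\mathbb C^3)$, almost surely. Lemma 5, Lemma 4(b) and (6) now give
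$$K^2+\chi=\dim_\Gamma A_2\ \ge\ \dim_\Gamma\overline{\operatorname{im}T_1}=3p\chi .$$
Letting $p\to1$ gives $K^2\ge2\chi$, contrary to the hypothesis. Hence $\Gamma$ is finite. This proves Theorem 2, and with it Theorem 1. ∎

## References

[AL] D. Aldous and R. Lyons, *Processes on unimodular random networks*, Electron. J. Probab. 12 (2007), 1454–1508.

[At] M. F. Atiyah, *Elliptic operators, discrete groups and von Neumann algebras*, Astérisque 32–33 (1976), 43–72.

[CG] P. C. Craighero and R. Gattazzo, *Quintic surfaces of $\mathbb P^3$ having a nonsingular model with $q=p_g=0$, $P_2\ne0$*, Rend. Sem. Mat. Univ. Padova 91 (1994), 187–198.

[CU] S. Coughlan and G. Urzúa, *On $\mathbb Z/3$-Godeaux surfaces*, arXiv:1609.02177.

[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book, Institut Fourier, 2012.

[DR] E. Dias and C. Rito, *$\mathbb Z/2$-Godeaux surfaces*, arXiv:2009.12645.

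[DW] I. Dolgachev and C. Werner, *A simply connected numerical Godeaux surface with ample canonical class*, J. Algebraic Geom. 8 (1999), 737–764. Erratum, ibid. 10 (2001), 397.

[FPP] F. Fallucca, R. Pignatelli and F. Polizzi, *The Picard number of fibred Mori dream surfaces*, arXiv:2608.29485.

[Gr] M. Gromov, *Kähler hyperbolicity and $L_2$-Hodge theory*, J. Differential Geom. 33 (1991), 263–292.

[HW] W. Hu and P. Wu, *Projective surfaces with infinite fundamental group and trivial profinite completion*, arXiv:2611.17847.

[Ko] J. Kollár, *Shafarevich Maps and Automorphic Forms*, Princeton University Press, 1995.

[MP] M. Mendes Lopes and R. Pardini, *On the algebraic fundamental group of surfaces with $K^2\le3\chi$*, arXiv:math/0512483.

[Re] M. Reid, *Surfaces with $p_g=0$, $K^2=1$*, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 25 (1978), 75–92.

[RTU] J. Rana, J. Tevelev and G. Urzúa, *The Craighero–Gattazzo surface is simply connected*, Compos. Math. 153 (2017), 557–585; arXiv:1506.03529.

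[SS] F.-O. Schreyer and I. Stenger, *An 8-dimensional family of simply connected Godeaux surfaces*, arXiv:2009.05357.

[Xi] G. Xiao, *$\pi_1$ of elliptic and hyperelliptic surfaces*, Internat. J. Math. 2 (1991), 599–615.
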